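\documentclass[10pt]{amsart}
\usepackage[centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bX}{\mathbb X}
\newcommand{\bn}{\mathbf n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\dist}{\operatorname{dist}}
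\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A polynomial rate of convergence in the M\'ezard--Parisi formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The free energy of a diluted spin glass with a convex interaction converges as the number $N$ of spins grows, and recent work identifies the limit with the M\'ezard--Parisi formula. We prove that the convergence takes place at a rate $N^{-c}$ at every positive temperature, on Poisson as well as on regular random hypergraphs. This covers the Viana--Bray model, random $K$-SAT and the Potts antiferromagnet. It also gives an explicit, much slower rate for the maximum cut and the independence ratio.

We regard the order parameter as a spin equipped with a filtration, and make two features of the adapted Wasserstein space of filtered processes quantitative. The first is that a short delay of information is a small perturbation. It implies that a local change of the system has almost no effect on a typical spin. The second is compactness. It implies that polynomially many local changes suffice to detect all relevant correlations.

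\medskip
\noindent\emph{keywords:} diluted spin glasses, filtered processes, adapted topologies, finite-size corrections
\end{abstract}

\maketitle

\section{Introduction}

The cavity method describes sparse random systems in the limit of infinitely many variables. Any instance that can be sampled or solved is finite. One would therefore like to know how many variables are needed before the description becomes accurate.

To formulate the question, fix a set $\Sigma$ of $q\ge2$ spin values, an integer $K\ge 2$ and a number $\beta\ge1$. Let $\theta\colon\Sigma^K\to[-\beta,0]$ and $h\colon\Sigma\to[-\beta,0]$ be random functions, and assume that the law of $\theta$ is invariant under permutations of the arguments. Any bounded interaction can be given this range by subtracting a constant. With independent copies $\theta_a$ and $h_i$, set
\[
H_N(\sigma)=\sum_a\theta_a(\sigma_{i(a,1)},\dots,\sigma_{i(a,K)})+\sum_{i\le N}h_i(\sigma_i),
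\qquad
F_N=\frac1N\,\EE\log\sum_{\sigma\in\Sigma^N}e^{H_N(\sigma)}.
\]
We call the terms $\theta_a$ \emph{factors} and consider two ensembles.
\begin{itemize}
\item In the \emph{Poisson ensemble} the number of factors is Poisson with mean $\alpha N$, and the indices are independent and uniform. The letter $D$ denotes a Poisson variable with mean $\alpha K$.
\item In the \emph{regular ensemble} every vertex has $d$ half-edges. There are $\lfloor dN/K\rfloor$ factors, and their arguments are attached to half-edges by a uniform injection. Here $\alpha=d/K$ and $D=d$.
\end{itemize}
For probability measures $\mu_1,\dots,\mu_K$ on $\Sigma^\ell$ put
\[
\Gamma_\ell(\mu_1,\dots,\mu_K)=\EE\int\prod_{a=1}^\ell\big(1-e^{\theta(x_1^a,\dots,x_K^a)}\big)\,\mu_1(dx_1)\cdots\mu_K(dx_K).
\]
The model is \emph{convex} if $\mu\mapsto\Gamma_\ell(\mu,\dots,\mu)$ is convex for every $\ell$. This is a version of the positivity conditions in \cite{PT04,COP19}.

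Our main result, Theorem~\ref{thm:main}, states that in a convex model $F_N$ is within $O(N^{-c})$ of its limit. To our knowledge, no explicit rate valid at all temperatures was known for these models.

\subsection{Different approaches to the limit}

There are two established routes to the convergence of $F_N$.

\medskip\noindent
{\bf Superadditivity \cite{GT04,BGT13}.}
Interpolating between one system and two smaller ones shows that $NF_N$ is almost superadditive. This proves that the limit exists and that $F_N$ cannot lie much above it. It does not say how far below the limit $F_N$ may be.

\medskip\noindent
{\bf The M\'ezard--Parisi formula \cite{MP01}.}
The second route identifies the limit. Its order parameter is usually written as a law on laws on laws, and so on. We use the equivalent language of filtrations.

\begin{definition}
A \emph{filtered space} of depth $r$ is a finite probability space $(\Omega,Q)$ with a filtration $\F_0\subset\dots\subset\F_r=2^\Omega$. A \emph{filtered spin} $\bX$ is a filtered space together with a map $X\colon\Omega\to\Sigma$.
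\end{definition}

Write $E_k$ for the conditional expectation given $\F_k$, and $m_k=k/r$. For $W\colon\Omega\to\R$ define
\begin{equation}\label{eq:rec}
\cE_rW=W,\qquad \cE_{k-1}W=\frac1{m_k}\log E_{k-1}\exp(m_k\,\cE_kW).
\end{equation}
The M\'ezard--Parisi functional is
\[
\cP(\bX)=\EE\,\cE_0\log\sum_{s\in\Sigma}\exp\Big(h(s)+\sum_{a\le D}\theta_a(s,X_{a,2},\dots,X_{a,K})\Big)
-\alpha(K-1)\,\EE\,\cE_0\,\theta(X_1,\dots,X_K).
\]
Here the $X$'s are independent copies of $\bX$ with the product filtration, and $D$, $h$, $\theta$, $\theta_a$ are held fixed in the recursion. Let $\cP_*$ be the infimum of $\cP$ over all filtered spins of all depths.

The upper bound on $F_N$ by $\cP_*$ goes back to \cite{FL03,PT04}. The matching lower bound for even-arity Ising models in the Poisson ensemble was proved in \cite{OAI26}. That proof lets $N\to\infty$ at a fixed depth and only afterwards lets the depth grow.

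\subsection{The rate of convergence}

\begin{theorem}\label{thm:main}
There are constants $c=c(q)>0$ and $C=C(q,K,\alpha)$ such that, in both ensembles and for all $N$,
\[
F_N\ge\cP_*-\exp(Ce^\beta)\,N^{-ce^{-\beta}}.
\]
If the model is convex, then
\[
|F_N-\cP_*|\le\exp(Ce^\beta)\,N^{-ce^{-\beta}}.
\]
\end{theorem}

Nothing is assumed about the phase of the model, and the number of steps of replica symmetry breaking may be infinite. The proof does not use the qualitative formula $\lim F_N=\cP_*$.

\begin{example}\label{ex:models}
The following models are convex. In (i)--(iii) we list $\Gamma_\ell(\mu,\dots,\mu)$ without the factor $(1-e^{-\beta})^\ell$.
\begin{enumerate}
\item[(i)] Random $K$-SAT with penalty $\beta$ for a violated clause: $\big(\frac12\mu(+,\dots,+)+\frac12\mu(-,\dots,-)\big)^K$.
\item[(ii)] The Potts antiferromagnet $\theta(x,y)=-\beta1_{x=y}$: $\sum_x\mu(x)^2$.
\item[(iii)] The softened hard-core model $\theta(x,y)=-\beta xy$ on $\Sigma=\{0,1\}$: $\mu(1,\dots,1)^2$.
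\item[(iv)] The Viana--Bray model $\theta(x,y)=Jxy-\beta/2$ on $\Sigma=\{\pm1\}$, with $J$ symmetric and $|J|\le\beta/2$. Expanding the product gives a nonnegative combination of squares of moments of $\mu$.
\end{enumerate}
\end{example}

Since the dependence on $\beta$ is explicit, we can pass to zero temperature.

\begin{corollary}\label{cor:ground}
Let $\theta$ and $h$ take values in $[-1,0]$, and suppose that the model $(\beta\theta,\beta h)$ is convex for every $\beta\ge1$. Then $e_N=N^{-1}\EE\max_\sigma H_N(\sigma)$ has a limit $e_\infty$, and for $N\ge 3$,
\[
|e_N-e_\infty|\le\frac{C}{\log\log N}.
\]
\end{corollary}

By Example~\ref{ex:models} this applies to MAX-$K$-SAT, to the maximum $q$-cut and, with $h(x)=x-1$, to the independence ratio. Another consequence concerns the evaluation of $\cP_*$, which by its definition involves nested laws of unbounded depth.

\begin{corollary}\label{cor:compute}
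Fix a convex model in which $\alpha$ is rational and $e^\theta$, $e^h$ take finitely many rational values with rational probabilities. Then $\cP_*$ can be computed to accuracy $\eps$ in time $\exp(\eps^{-O(1)})$.
\end{corollary}

\begin{remark}
We make no claim that the exponent in Theorem~\ref{thm:main} is optimal. It deteriorates as $\beta$ grows, and we do not obtain a polynomial rate at zero temperature. Unlike \cite{OAI26}, we require bounded interactions.
\end{remark}

\subsection{Filtered processes and delayed information}

The starting point of the proof is the theory of Bartl, Beiglb\"ock, Pammer, Schrott and Zhang \cite{BBPSZ25}. They compare processes with general filtrations through couplings that may anticipate by a time $\eps$, at the price $\eps$. Information that arrives slightly later thus makes only a slight difference. In the resulting space, a family is precompact as soon as the laws of its members are tight. We use a quantitative form of each statement, with the exponent $m_k$ playing the role of time.

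The main task is to show that a few randomly chosen spins of a large system behave in \eqref{eq:rec} like independent filtered spins. We attach many small random perturbations to the system, so that one more of them hardly changes its law. Each perturbation is switched on or off by a coin. Revealing the coin one level later changes the underlying measure by only $O(1/r)$, but it removes the coin from $\F_k$. Both versions must look like the original system. Hence the coin carries almost no information about a typical other spin (Lemma~\ref{lem:coin}).

This controls one correlation for each type of perturbation, and a system of size $N$ can accommodate only polynomially many types. A net in the space of filtered spins would be far too large. We therefore embed filtered spins in a Hilbert space and show that they all lie within $\eps$ of one subspace of dimension $\eps^{-O(1)}$, whatever the depth (Theorem~\ref{thm:width}).

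\subsection{Related literature}

The closest work is \cite{OAI26}. From it we take the expansion of \eqref{eq:rec} over finite trees and the choice of a uniformly sampled site as the trial state. It also contains a delay argument: branching depths of replica trees are moved by one level, within an induction on the number of replicas. Our delay acts on the filtration, and there is no such induction. Panchenko has given further treatments of the formula, including diluted Potts models and the zero-temperature problem for $K$-SAT \cite{Pa26a,Pa26b,Pa26c}. Computability of the $3$-SAT threshold is the subject of \cite{OAI26b}. For regular graphs, a variational formula over invariant kernels was obtained in \cite{COP19}. For Gaussian mean-field models, a comparison of system sizes with an explicit rate appears in \cite{Ho26}.

Several standard tools enter the proof. The cavity scheme is that of \cite{ASS03}, and invariance under one more perturbation is stochastic stability in the sense of \cite{AC98}. The coordinates of our embedding are adapted functions as in \cite{HK84}; a different embedding, by higher rank signatures, is given in \cite{BLO23}. The approximating subspaces are hyperbolic crosses \cite{Sm63}. The determinant arguments in Proposition~\ref{prop:tests} are variants of the elliptical potential lemma, see e.g.\ \cite{APS11}.

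\subsection{Organization of the article}

Section~\ref{sec:background} collects the properties of the recursion and its expansion over trees. Section~\ref{sec:compact} contains the quantitative compactness theorem. In Section~\ref{sec:delay} we combine it with the delay argument to decouple randomly chosen spins. Section~\ref{sec:free} completes the proofs of the results stated above. The interpolation bound is proved in Appendix~\ref{app:upper}.

\section{Notation and background on filtered spins}\label{sec:background}

\subsection{Notations and conventions}

We write $\delta=1/r$ and call $k\in\{0,\dots,r\}$ a \emph{level}. Products of filtered spaces carry the product measure and the product filtration. The symbols $E$ and $E_k$ refer to a given filtered space, while $\EE$ averages over all randomness present. The standard basis of $\R^\Sigma$ is $(e_s)$, and $|\cdot|$ is the Euclidean norm. The oscillation of a function is its maximum minus its minimum. Until the end of Section~\ref{sec:delay}, constants $c,C$ depend only on $q$.

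\subsection{Tilting}

Abbreviate $W_k=\cE_kW$. The map $W\mapsto W_k$ is monotone and commutes with the addition of constants. It is additive for functions that depend on different factors of a product space. By \eqref{eq:rec} and summation by parts,
\begin{equation}\label{eq:density}
\rho_k=\exp\Big(\sum_{j=1}^km_j(W_j-W_{j-1})\Big)
\ \text{ is a martingale, and }\
\rho_r=\exp\Big(W-\delta\sum_{j=0}^{r-1}W_j\Big).
\end{equation}
The \emph{tilt} of $Q$ by $W$ is $Q^W=\rho_rQ$. If $\cE^W$ denotes the recursion under $Q^W$, backward induction gives
\begin{equation}\label{eq:cocycle}
\cE_k(W+W')=\cE_kW+\cE^W_kW',\qquad (Q^W)^{W'}=Q^{W+W'}.
\end{equation}
Suppose that $W$ has oscillation at most $b$. Then $e^{-b}\le\rho_k\le e^b$. For $k\ge1$, Jensen's inequality and Hoeffding's lemma give
\begin{equation}\label{eq:freeze}
E_0W_k\le W_0\le m_k^{-1}\log E_0e^{m_kW_k}\le E_0W_k+m_kb^2.
\end{equation}

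\subsection{Expansion over trees}

For $1\le k\le r$ define
\[
f_k(z)=\int_0^z(1-m_ku)^{-1/k}\,du=z+\sum_{p\ge2}c_{k,p}z^p,
\qquad
\beta_k=\frac{1-e^{-m_k\beta}}{m_k}.
\]
The binomial series and the identity $m_k/k=\delta$ show that
\begin{equation}\label{eq:fk}
0<c_{k,p}\le\delta/p,\qquad 1\le f_k'\le e^{\beta\delta}\ \text{ on }[0,\beta_k].
\end{equation}

A \emph{tree} is either the leaf $\bullet$, which has level $\lev\bullet=r$, or a tuple $T=(k;T_1,\dots,T_p)$ with $p\ge2$, where $T_1,\dots,T_p$ are trees of level greater than $k\ge 0$. In the second case $\lev T=k$. We write $|T|$ for the number of leaves and define weights by
\[
w(\bullet)=1,\qquad w(T)=c_{k+1,p}\,w(T_1)\cdots w(T_p).
\]
To a random vector $A$ on a filtered space we associate the martingales
\[
A^\bullet_j=E_jA,\qquad A^T_j=E_j\big[A^{T_1}_{k}\otimes\dots\otimes A^{T_p}_{k}\big],\qquad 0\le j\le r.
\]
If $A$ and $B$ take values in the same space and live on different factors of a product, then induction on $T$ gives
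\begin{equation}\label{eq:product}
\ip AB^T_j=\ip{A^T_j}{B^T_j}.
\end{equation}
For $A(\omega)=e_\omega\in\R^\Omega$, the vector $A^T_0$ is a probability measure on $\Omega^{|T|}$, the \emph{replica law}. For real $V$, the number $V_0^T$ is the mean of $\prod_aV(\omega^a)$ under this law.

\begin{lemma}\label{lem:expansion}
Let $0\le V\le1-e^{-\beta}$ and $W=\log(1-V)$. Set $Z_k=(1-e^{m_kW_k})/m_k$ for $k\ge1$, and $Z_0=-W_0$. Then for $k\geq 1$ we have $Z_k\in[0,\beta_k]$ and $Z_{k-1}=f_k(E_{k-1}Z_k)$. For every $k$,
\[
Z_k=\sum_{\lev T\ge k}w(T)\,V^T_k.
\]
\end{lemma}

\begin{proof}
The range of $Z_k$ follows from $-\beta\le W_k\le0$. By \eqref{eq:rec}, $e^{m_kW_{k-1}}=1-m_kE_{k-1}Z_k$, and solving for $Z_{k-1}$ gives the recursion. The expansion follows by backward induction from $Z_r=V$. Indeed, the linear term of $f_k$ reproduces the trees of level at least $k$, and the other terms create those of level $k-1$. All summands are nonnegative.
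\end{proof}

Applying the lemma to constant $V$ yields
\begin{equation}\label{eq:mass}
\sum_{|T|=\ell}w(T)=\frac1\ell,\qquad \sum_{\lev T\ge k}w(T)(1-e^{-\beta})^{|T|}=\beta_k.
\end{equation}

\section{Quantitative compactness}\label{sec:compact}

In this section we embed filtered spins in a Hilbert space and bound the number of dimensions they occupy. Fix $\gamma=2^{-12}$. Let $\cH$ be the space of families $x=(x^T)_T$, with $x^T\in(\R^\Sigma)^{\otimes|T|}$, for which
\[
\|x\|^2=\sum_Tw(T)\gamma^{|T|}|x^T|^2<\infty.
\]
Let $\Pi_k$ be the projection onto the coordinates with $\lev T\ge k$. For a filtered spin put $M^T_k=(e_X)^T_k$. Each $M_k^T$ is a probability vector. By \eqref{eq:mass}, $\sum_Tw(T)\gamma^{|T|}\le2\gamma$, so $M_k=(M^T_k)_T$ is a martingale in the unit ball of $\cH$. By \eqref{eq:fk}, we also have
\begin{equation}\label{eq:onelevel}
\|(\Pi_k-\Pi_{k+1})M_j\|^2\le\delta\sum_{p\ge2}(2\gamma)^p\le\delta\qquad(k<r).
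\end{equation}

\begin{theorem}\label{thm:width}
There is an integer $C_0=C_0(q)$ with the following property. If $r$ is a power of $2$ and $0<\eps\le1/2$, then there is a subspace $\cH_\eps\subset\cH$ of dimension at most $\eps^{-C_0}$ such that every filtered spin of depth $r$ satisfies
\[
E\dist(M_r,\cH_\eps)^2\le\eps^2.
\]
\end{theorem}

The reason is that moving a branching level changes $M^T$ only slightly on average, and that these gains multiply over the nodes of $T$. Give $\{0,\dots,r-1\}$ the uniform measure. Let $\mathsf A_n$ average a function over the $2^n$ dyadic intervals of generation $n$. The Haar projections $\Delta_0=\mathsf A_0$ and $\Delta_n=\mathsf A_n-\mathsf A_{n-1}$ are mutually orthogonal and have rank at most $2^n$.

\begin{lemma}\label{lem:haar}
Let $A^1,\dots,A^p$, $p\ge2$, be martingales in Euclidean spaces, bounded by $1$. Let $I\subset\{s,\dots,r-1\}$ be an interval and $g(t)=1_I(t)\,A^1_t\otimes\dots\otimes A^p_t$. Then $E_s\|\Delta_ng\|_{L^2}^2\le3p^22^{-n}$.
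\end{lemma}

\begin{proof}
The case $n=0$ is clear. For $n\ge1$ we bound $\|g-\mathsf A_{n-1}g\|_{L^2}^2$. At most two intervals of generation $n-1$ meet $I$ without being contained in it, and each contributes at most $2^{1-n}$. If $[t_0,t_1]\subset I$ is such a dyadic interval and $t\in[t_0,t_1]$, then
\[
E_s|g(t)-g(t_0)|^2\le p\sum_{c=1}^pE_s|A^c_{t_1}-A^c_{t_0}|^2.
\]
By orthogonality of martingale increments, the right-hand sides sum to at most $p^2$. The total is at most $2^{1-n}(2+p^2)\le3p^22^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
A \emph{shape} $\fs$ is a tree with its levels erased. A shape with $\ell$ leaves has fewer than $2\ell$ vertices, so there are at most $16^\ell$ of them. Let $\mathcal N$ be the set of internal nodes of $\fs$. For $t\in\{0,\dots,r-1\}^{\mathcal N}$, let $g_\fs(t)=M_r^T$ if $t$ increases strictly from parents to children and $T$ is the resulting tree. Otherwise let $g_\fs(t)=0$. For a multi-index $\bn=(n_v)_{v\in\mathcal N}$, put $\Delta_\bn=\bigotimes_v\Delta_{n_v}$ and $|\bn|=\sum_v n_v$.

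\smallskip\noindent
\emph{Step 1: Mixed regularity.} We claim that
\begin{equation}\label{eq:mixed}
E\|\Delta_\bn g_\fs\|^2_{L^2}\le12^\ell\,2^{-|\bn|/2}.
\end{equation}
Split $\mathcal N$ according to the parity of the distance to the root, and choose a class $\mathcal N'$ with $\sum_{v\in\mathcal N'}n_v\ge|\bn|/2$. Drop the projections in the other variables, which can only increase the norm, and fix the values of those variables. Every edge between internal nodes has exactly one end in $\mathcal N'$. The order constraints therefore become $t_v\in I_v$, $v\in\mathcal N'$, with fixed intervals $I_v$.

We build the projected function from the leaves upwards. To a subtree we attach a random vector that takes values in the $L^2$ space of the free variables of that subtree. Projections in different variables commute with tensor products and with conditional expectations. There are three cases.
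\begin{itemize}
\item A leaf carries the martingale $M^\bullet$, which is bounded by $1$.
\item A node outside $\mathcal N'$ has a fixed level. It carries the martingale closed by the tensor product of its children's vectors at that level. This martingale is bounded by the product of their bounds.\item A node $v\in\mathcal N'$ with $p_v$ children is needed only at the fixed level $s$ of its parent. It carries $E_s\Delta_{n_v}g$, where $g$ is formed from $I_v$ and the children's martingales as in Lemma~\ref{lem:haar}. The squared bound is multiplied by $3p_v^22^{-n_v}$.
\end{itemize}
If the root belongs to $\mathcal N'$, we apply Lemma~\ref{lem:haar} there with $s=0$ and keep the second moment. Since $p\le2^{p-1}$ and $\sum_{v}(p_v-1)=\ell-1$, we have $\prod_v3p_v^2\le12^\ell$. This proves \eqref{eq:mixed}.

\smallskip\noindent
\emph{Step 2: The subspace.} Let $L=\lceil8\log_2(1/\eps)\rceil$. Let $\cH_\eps$ be spanned by the ranges of $\Delta_\bn$ with $|\bn|\le L$, on shapes with at most $L$ leaves, restricted to admissible $t$. Each shape has at most $4^L$ such multi-indices, so
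\[
\dim\cH_\eps\le\sum_{\ell\le L}(16q)^\ell\,4^L2^L\le(256q)^L\le\eps^{-C_0}.
\]
We have $w(T)\le\delta^{|\mathcal N|}$ by \eqref{eq:fk}. Moreover, $\sum_{|\bn|>L}2^{-|\bn|/2}\le2^{-L/4}7^\ell$. Hence
\[
E\dist(M_r,\cH_\eps)^2\le\sum_{\ell>L}\gamma^\ell+2^{-L/4}\sum_{\ell\ge1}(16\cdot12\cdot7\gamma)^\ell\le2^{-L/4}\le\eps^2.\qedhere
\]
\end{proof}

A perturbation of a spin system can probe only those directions of $\cH$ that come from filtered spins. Let $\cS_l$ be the set of vectors $\Pi_lM_l$ of filtered spins with trivial $\F_l$. Conditioning on an atom of $\F_l$ shows that $\Pi_lM_l\in\cS_l$ pointwise for every filtered spin. The next result says that a few of these directions capture almost all of the quadratic variation of $M$.

\begin{proposition}\label{prop:tests}
Let $0<\eps\le1/2$ and $\eta^2=\eps^{C_0+3}$. There is $J\le\eps^{-C}$ such that the following holds whenever $r$ is a power of $2$. For each $l$ there are a set $\cU_l\subset\cS_l$ with at most $J$ elements and vectors $\hat u\in\cH$, $u\in\cU_l$, of norm at most $\eta^{-2}$, such that the remainders
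\[
R_{k,l}=\Pi_l(M_l-M_k)-\sum_{u\in\cU_l}\ip u{M_l-M_k}\,\hat u
\]
satisfy $\sum_jE\|R_{k_j,k_{j+1}}\|^2\le C\eps^2$ for every filtered spin and all levels $k_0<k_1<\cdots$.
\end{proposition}

\begin{proof}
We use the following consequence of the variational principle for eigenvalues. If $S\ge0$ is a trace class operator whose compression to the complement of some subspace of dimension at most $n$ has trace at most $t$, then
\begin{equation}\label{eq:logdet}
\log\det(1+S/\eta^2)\le n\log(1+\|S\|/\eta^2)+t/\eta^2.
\end{equation}

\noindent
\emph{Step 1: Choice of $\cU_l$.} Start from the empty set and write $G=\sum_{u\in\cU_l}u\otimes u$. As long as some $u\in\cS_l$ satisfies $\ip u{(\eta^2+G)^{-1}u}>1$, add it to $\cU_l$. Each addition at least doubles $\det(1+G/\eta^2)$. By Theorem~\ref{thm:width} and Jensen's inequality, $\cS_l$ lies within $\eta/2$ of $\Pi_l\cH_{\eta/2}$. After $n$ additions, \eqref{eq:logdet} therefore gives
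\[
n\log2\le(2/\eta)^{C_0}\log(1+n/\eta^2)+n/4.
\]
As $\log(1+x)\le\sqrt x$, the procedure stops after at most $J=9(2/\eta)^{2C_0}\eta^{-2}$ steps. At that point,
\begin{equation}\label{eq:span}
\ip uy^2\le\ip y{(\eta^2+G)y}\qquad\text{for all }u\in\cS_l,\ y\in\cH.
\end{equation}
Put $\hat u=(\eta^2+G)^{-1}u$.

\smallskip\noindent
\emph{Step 2: The remainder.} Let $S_k=E[M_k\otimes M_k]$, $x=M_l-M_k$ and $y=(\eta^2+G)^{-1}\Pi_lx$. Then $y\in\Pi_l\cH$ and $R_{k,l}=\eta^2y$. Averaging \eqref{eq:span} over $u=\Pi_lM_l$, with $y$ held fixed, gives
\[
\ip y{(\eta^2+S_l)y}\le2\ip y{(\eta^2+G)y}=2\ip xy.
\]
By the Cauchy--Schwarz inequality, $\ip xy\le2\ip x{(\eta^2+S_l)^{-1}x}$. Also $\|R_{k,l}\|^2\le\eta^2\ip xy$ and $E[x\otimes x]=S_l-S_k$. Concavity of $\log\det$ now yields
\[
E\|R_{k,l}\|^2\le2\eta^2\tr\big((\eta^2+S_l)^{-1}(S_l-S_k)\big)\le2\eta^2\log\frac{\det(1+S_l/\eta^2)}{\det(1+S_k/\eta^2)}.
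\]
The sum telescopes. By \eqref{eq:logdet} and Theorem~\ref{thm:width}, it is at most $2\eps^3\log(1+\eta^{-2})+2\eps^2\le C\eps^2$.
\end{proof}

Proposition~\ref{prop:tests} leaves out the trees whose level lies between $k$ and $l$. Their contribution is small.

\begin{lemma}\label{lem:inside}
For $k<l$,
\[
\sum_{j=k+1}^lE\|(\Pi_j-\Pi_l)(M_j-M_{j-1})\|^2\le(l-k)\delta\,E\|M_l-M_k\|^2.
\]
\end{lemma}

\begin{proof}
The left-hand side equals the sum of $w(T)\gamma^{|T|}E|M^T_t-M^T_k|^2$ over all trees $T=(t;T_1,\dots,T_p)$ with $k<t<l$. Since $M^T_k$ is the best $\F_k$-measurable approximation of $M_t^T$,
\[
E|M^T_t-M^T_k|^2\le E\Big|\bigotimes_cM^{T_c}_t-\bigotimes_cM^{T_c}_k\Big|^2\le p\sum_cE|M^{T_c}_l-M^{T_c}_k|^2.
\]
Now sum over $T$, using $w(T)\le(\delta/p)\prod_cw(T_c)$ and $\sum_{p\ge2}p(2\gamma)^{p-1}\le1$.
\end{proof}

\section{Delayed information and decoupling}\label{sec:delay}

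This section applies to an arbitrary spin system. Its main result, Theorem~\ref{thm:decouple}, states that a perturbation of polynomial size decouples randomly chosen spins.

\subsection{The perturbation}\label{ssec:pert}

Let $\eps\le 1/2$ be a power of $1/2$, and take $\eta$ and $J$ from Proposition~\ref{prop:tests}. Choose an integer $C_1=C_1(q)$ so large that
\begin{equation}\label{eq:param}
\tau:=\eps^{C_1}\le\eps^3\eta^4J^{-2},\qquad\text{and set}\qquad r=\tau^{-4},\quad k_0=\eps r.
\end{equation}
A \emph{block} is a pair $(k,l)$ of consecutive multiples of $\tau r$ in $[k_0,r]$.

For each block $(k,l)$ and each $u\in\cU_l$, fix a filtered spin $\bX'$ with trivial $\F'_l$ and $\Pi_lM'_l=u$. Let $j\in\{k,k+1,l,l+1\}$, $j\le r$. A \emph{mark} of type $(k,l,u,j)$ at a site $i$ consists of a fresh copy of $\bX'$ and an independent fair coin $\chi\in\{0,1\}$ that is revealed at level $j$. Its energy is $\chi W^i$, where
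\[
W^i=\log(1-\gamma1_{\sigma_i=X'})\in[-1,0].
\]
There are at most $4J/\tau$ types. Fix $C_2=C_2(q)$ with $\eps^{-C_2}\ge4J\tau^{-1}\delta^{-2}$.

Now let a random finite probability space be given, carrying $\Sigma$-valued variables $\sigma_i$ indexed by a finite nonempty set of \emph{sites}. We reveal this space at level $r$. Attach a Poisson number of marks with mean
\[
\nu\ge\eps^{-C_2},
\]
with independent uniform types and sites. Let $(\Omega,Q)$ be the product filtered space, tilted by the total energy of the marks. By \emph{disorder} we mean the given space together with the types and sites of the marks. We write $M(i)$ for the martingale in $\cH$ associated with $\sigma_i$ on $(\Omega,Q)$.

Finally, define a random filtered spin $\bX$ as follows. Draw an atom of $\F_{k_0}$ according to $Q$ and condition $(\Omega,Q)$ on it. Then adjoin a uniform site $i$, revealed at level $0$, and put $X=\sigma_i$.

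\begin{theorem}\label{thm:decouple}
Let $W\colon\Sigma^p\to\R$ have oscillation at most $b$, and at most $\beta$ in each single argument. Let $i_1,\dots,i_p$ be independent uniform sites. Given $\bX$, let $X_1,\dots,X_p$ be independent copies of it. Then
\[
\big|\EE\,\cE_0W(\sigma_{i_1},\dots,\sigma_{i_p})-\EE\,\cE_0W(X_1,\dots,X_p)\big|\le\eps b^2+Cp\,e^{b+3\beta}\eps^{ce^{-\beta}}.
\]
\end{theorem}

\subsection{Delaying a coin}

Let $i,i'$ be independent uniform sites. Fix a block $(k,l)$ and $u\in\cU_l$. A superscript $i$ on $M$ or $E$ indicates that we work on the product of $(\Omega,Q)$ with $\bX'$, tilted by $W^i$. Up to level $l$, the filtration of this product is that of $\Omega$.

\begin{lemma}\label{lem:coin}
For $j\in\{k,l\}$ we have $\EE\|\Pi_j(M^i_j(i')-M_j(i'))\|^2\le C\delta$.
\end{lemma}

\begin{proof}
For $j=r$ both vectors equal $e_{\sigma_{i'}}$, so let $j<r$. Consider the function of the disorder
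\[
\Lambda=\text{the average over $i'$ of }E\|\Pi_{j+1}M_j(i')\|^2\in[0,1].
\]
Let system $A$ have one additional mark of type $(k,l,u,j)$ at $i$. Let system $B$ have one of type $(k,l,u,j+1)$ instead.

\smallskip\noindent
\emph{Step 1: Stability.} The number of marks of a given type is Poisson with mean at least $\delta^{-2}$. Adding one changes its law by at most $\delta$ in total variation. Hence
\begin{equation}\label{eq:stable}
|\EE\Lambda^A-\EE\Lambda^B|\le2\delta.
\end{equation}

\noindent
\emph{Step 2: The delay hardly changes the measure.} By \eqref{eq:cocycle}, $Q^A$ and $Q^B$ are tilts of the same product measure by the same function $\chi W^i$. Their filtrations differ only at level $j$. Denote the two recursions by $W^A_t$ and $W^B_t$. For $t>j$ both equal $\chi W^i_t$. Put
\[
g(m,x)=\frac1m\log\frac{1+e^{mx}}2.
\]
Then $W^B_j=g(m_{j+1},W^i_j)$. The values $W^A_t$, $t<j$, are obtained by running the recursion of $B$ from $g(m_j,W^i_j)$ in place of $W^B_j$. Since $g$ extends smoothly to $[0,1]\times[-1,0]$, we get $|W^A_t-W^B_t|\le C\delta$ for $t<j$. Trivially $|W^A_j-W^B_j|\le1$. The formula for $\rho_r$ in \eqref{eq:density} gives
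\begin{equation}\label{eq:delay}
e^{-C\delta}\le dQ^A/dQ^B\le e^{C\delta}.
\end{equation}

\noindent
\emph{Step 3: The information in the coin.} The vector $U=\Pi_{j+1}M_{j+1}(i')$ is the same in $A$ and $B$, because the transition kernels from level $j+1$ onwards agree. With $\F_j$ referring to $\Omega$, and omitting the average over $i'$,
\[
\Lambda^A=E^A\big\|E^A[U|\F_j,\chi]\big\|^2,\qquad
\Lambda^B=E^B\big\|E^B[U|\F_j]\big\|^2=E^A\big\|E^A[U|\F_j]\big\|^2+O(\delta).
\]
The last equality uses \eqref{eq:delay}. Now $E^A[U|\F_j,\chi]$ equals $\Pi_{j+1}M_j(i')$ if $\chi=0$, and $\Pi_{j+1}M^i_j(i')$ if $\chi=1$. With $\pi=Q^A(\chi=1|\F_j)$, it follows that
\[
\Lambda^A-\Lambda^B=E^A\Big[\pi(1-\pi)\big\|\Pi_{j+1}(M^i_j(i')-M_j(i'))\big\|^2\Big]+O(\delta).
\]
The density of $Q^A$ with respect to the product measure lies in $[e^{-1},e]$. In particular $\pi(1-\pi)\ge c$. The claim follows from \eqref{eq:stable} and \eqref{eq:onelevel}.
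\end{proof}

We convert this into a covariance bound. Put $v_{k,l}=\EE\|M_l(i)-M_k(i)\|^2$. The sum of $v_{k,l}$ over all blocks is at most $1$.

\begin{lemma}\label{lem:cov}
The variables $\xi_i=\ip u{M_l(i)-M_k(i)}$ satisfy
\[
\EE\big|E_k[\xi_i\xi_{i'}]\big|\le C\eps^{-1}(\tau^2+\tau v_{k,l}).
\]
\end{lemma}

\begin{proof}
Let $U=\ip u{M_l(i')}$ and $U^i=\ip u{M^i_l(i')}$. Recall that $u=\Pi_lu$ and $\sqrt\delta=\tau^2$. Lemma~\ref{lem:coin}, at the levels $l$ and $k$, gives
\[
\EE|U^i-U|\le C\tau^2,\qquad\EE|E^i_kU^i-E_kU|\le C\tau^2.
\]
On $\F_l$-measurable variables, $E^i_k=E_k[\rho\,\cdot\,]$, where $\rho=\rho_l/\rho_k\le e^2$ is formed from $W^i$. Thus
\begin{equation}\label{eq:rhoxi}
\EE\big|E_k[\rho\,\xi_{i'}]\big|=\EE\big|E_k[\rho U]-E_kU\big|\le C\tau^2.
\end{equation}

Let $Z_j$ be associated with $W^i$ as in Lemma~\ref{lem:expansion}. By \eqref{eq:product}, $Z_l=\ip u{M_l(i)}$. Summation by parts gives
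\[
\rho=e^{-m_lW^i_k}(1-m_lZ_l)\exp\Big(-\delta\sum_{k<j<l}(W^i_j-W^i_k)\Big).
\]
By \eqref{eq:fk} with $\beta=1$, we have $|Z_j-E_jZ_l|\le C\tau$ for $k\le j\le l$. Moreover, $W^i_j$ is a Lipschitz function of $(m_j,Z_j)\in[0,1]\times[0,2\gamma]$. Hence $|W^i_j-W^i_k|\le C(\tau+|E_j\xi_i|)$, and so
\[
\EE\big|\rho-e^{-m_lW^i_k}(1-m_lZ_l)\big|^2\le C\tau^2(\tau^2+v_{k,l}).
\]
Finally,
\[
E_k\big[e^{-m_lW^i_k}(1-m_lZ_l)\,\xi_{i'}\big]=-m_le^{-m_lW^i_k}E_k[\xi_i\xi_{i'}],
\]
and $m_le^{-m_lW^i_k}\ge\eps$. Combine these two displays with \eqref{eq:rhoxi}, the Cauchy--Schwarz inequality and $\EE\xi_{i'}^2\le v_{k,l}\le 1$.
\end{proof}

\subsection{Decoupling}

In the next statement we fix the disorder and an atom of $\F_{k_0}$, and work on the product of the conditioned space with a further filtered space $\widetilde\Omega$. The expectation $\EE$ includes the choice of the atom under $Q$.

\begin{proposition}\label{prop:bracket}
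Let $y$ be an $\cH$-valued martingale on $\Omega\times\widetilde\Omega$ with $\|y\|\le Y$, where $Y$ is a constant. Both $\widetilde\Omega$ and $y$ may depend on the disorder, the atom and auxiliary randomness, but not on the uniform site $i$. Then
\[
\sum_{\text{blocks }(k,l)}\EE\big|E_k\ip{\Pi_l(M_l(i)-M_k(i))}{y_l-y_k}\big|\le C\eps Y.
\]
\end{proposition}

\begin{proof}
Decompose $\Pi_l(M_l(i)-M_k(i))$ as in Proposition~\ref{prop:tests}. Since $\sum\EE\|y_l-y_k\|^2\le Y^2$, the remainders contribute at most $C\eps Y$.

For $u\in\cU_l$ put $\zeta=\ip{\hat u}{y_l-y_k}$, and let $s_i$ be the sign of $E_k[\xi_i\zeta]$. These signs are measurable at level $k$. Writing $\mathrm{Av}$ for averages over sites, we obtain
\[
\mathrm{Av}_i\big|E_k[\xi_i\zeta]\big|=E_k\big[\zeta\,\mathrm{Av}_i\,s_i\xi_i\big]\le(E_k\zeta^2)^{1/2}\big(\mathrm{Av}_{i,i'}|E_k[\xi_i\xi_{i'}]|\big)^{1/2}.
\]
There are at most $1/\tau$ blocks, so the bounds of Lemma~\ref{lem:cov} sum to at most $C\tau/\eps$. By the Cauchy--Schwarz inequality, the terms with $u\in\cU_l$ contribute at most $CJ\eta^{-2}(\tau/\eps)^{1/2}Y$ in total. This is at most $C\eps Y$ by \eqref{eq:param}.
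\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decouple}]
By \eqref{eq:freeze}, replacing $\cE_0$ by $\cE_{k_0}$ in the first term costs at most $\eps b^2$. From now on we condition on the atom of $\F_{k_0}$. We move the arguments of $W$, one at a time, to independent copies of the conditioned space. After $p$ moves we reach the second term, so it suffices to bound the cost of one move.

\smallskip\noindent
\emph{Step 1: Isolating one argument.} Let $\widetilde\Omega$ be the product of the copies introduced so far. Let $i$ be the site of the argument to be moved, and fix the other sites. We regard $W$ as a random function of the remaining argument $s\in\Sigma$, defined on $\Omega\times\widetilde\Omega$ and not depending on $i$. Write
\[
W(s)=W^\circ+\log(1-B(s)),\qquad W^\circ=\max_sW(s),\qquad 0\le B\le\kappa:=1-e^{-\beta}.
\]
Let $Q'$ be the tilt of the measure on $\Omega\times\widetilde\Omega$ by $W^\circ$. Denote its conditional expectations by $E'_j$ and its density martingale by $\rho_j\le e^b$. By \eqref{eq:cocycle}, the term $\cE_{k_0}W^\circ$ appears both before and after the move, and cancels.

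Let $Z_j$ be the process of Lemma~\ref{lem:expansion} for $V=B(\sigma_i)$ under $Q'$. Form the martingales $B^T$ under $Q'$, and abbreviate $M=M(i)$, which is formed under $Q$. After the move, $\sigma_i$ and $B$ live on different factors. By \eqref{eq:product}, $Z_{k_0}$ is then replaced by
\[
Z^*=\sum_{\lev T\ge k_0}w(T)\ip{M^T_{k_0}}{B^T_{k_0}}.
\]
The map $z\mapsto m_{k_0}^{-1}\log(1-m_{k_0}z)$ is $e^\beta$-Lipschitz on $[0,\beta_{k_0}]$. The cost of the move is therefore at most $e^\beta\EE|Z_{k_0}-Z^*|$.

\smallskip\noindent
\emph{Step 2: A linear equation for the difference.} Fix $L\ge1$ and define
\[
Z^L_j=\sum_{\lev T\ge j,\ |T|\le L}w(T)\ip{M^T_j}{B^T_j},\qquad
\bar Z^L_j=\sum_{\lev T\ge j,\ |T|\le L}w(T)\ip{M^T_{j-1}}{B^T_{j-1}}.
\]
Each inner product lies in $[0,\kappa^{|T|}]$. Thus \eqref{eq:mass} gives $\bar Z_j^L\in[0,\beta_j]$ and $|Z^*-Z^L_{k_0}|\le e^\beta\kappa^L$. Expanding $f_j$, we find
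\[
f_j(\bar Z^L_j)=Z^L_{j-1}+t_j,
\]
where $t_j\ge0$ is a sum over trees of level $j-1$ with more than $L$ leaves. In particular $\sum_jt_j\le e^\beta\kappa^L$.

Put $d_j=Z_j-Z^L_j$ and $g_j=E'_{j-1}Z^L_j-\bar Z^L_j$. Then $d_r=0$, and the mean value theorem and \eqref{eq:fk} give
\[
d_{j-1}=\lambda_j(E'_{j-1}d_j+g_j)+t_j
\]
with predictable $\lambda_j\in[1,e^{\beta\delta}]$. Let $a_j=\prod_{k_0<t\le j}\lambda_t\le e^\beta$. Iterating, we get
\[
\Big|d_{k_0}-E'\sum_{j>k_0}a_jg_j\Big|\le e^{2\beta}\kappa^L.
\]

Define $y_j^T=\rho_j\gamma^{-|T|}B^T_j$ if $|T|\le L$, and $y^T_j=0$ otherwise. Then $y$ is an $\cH$-valued martingale under the untilted measure. It does not depend on $i$, and it is bounded by $Y=e^b(2q/\gamma)^{L/2}$. As $M$ is a martingale under the same measure,
\[
\rho_{j-1}g_j=E_{j-1}\ip{\Pi_j(M_j-M_{j-1})}{y_j-y_{j-1}}.
\]
Consequently,
\begin{equation}\label{eq:bracket}
E'\sum_{j>k_0}a_jg_j=E\sum_{j>k_0}a_j\ip{\Pi_j(M_j-M_{j-1})}{y_j-y_{j-1}}.
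\end{equation}

\noindent
\emph{Step 3: Summation over blocks.} For each block $(k,l)$ and $k<j\le l$, we make two replacements in \eqref{eq:bracket} and bound the errors by the Cauchy--Schwarz inequality. First replace $a_j$ by $a_k$. Since $|a_j-a_k|\le\beta\tau e^\beta$, the total error is at most $\beta\tau e^\beta Y$. Then replace $\Pi_j$ by $\Pi_l$. By Lemma~\ref{lem:inside}, the total error is at most $\sqrt\tau e^\beta Y$. By orthogonality of increments, what remains is
\[
\sum_{(k,l)}E\big[a_k\,E_k\ip{\Pi_l(M_l-M_k)}{y_l-y_k}\big].
\]
Proposition~\ref{prop:bracket} bounds the mean absolute value of this sum by $Ce^\beta\eps Y$. Altogether, one move costs at most $Ce^{3\beta}(\eps Y+\kappa^L)$.

Choose $L=\lceil\log(1/\eps)/\log(2q/\gamma)\rceil$. Then $\eps Y\le Ce^b\sqrt\eps$ and $\kappa^L\le\exp(-e^{-\beta}L)\le\eps^{ce^{-\beta}}$. This proves the theorem.
\end{proof}

\section{Convergence of the free energy}\label{sec:free}

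We now insert Theorem~\ref{thm:decouple} into the cavity scheme. Constants $C$ and $O(\cdot)$ may depend on $q$, $K$ and $\alpha$. Since $F_N$ and $\cP_*$ are $O(\beta)$, we may assume that $N$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound for convex models is Proposition~\ref{prop:upper}, so we prove the lower bound. Let $\nu=N^{1/4}$, and let $\eps$ be the smallest power of $1/2$ with $\eps^{-C_2}\le\nu$. We use the marks of Section~\ref{ssec:pert}, with these parameters, for all system sizes up to $N$.

The \emph{value} of a marked system with $n$ vertices is
\[
n\log q+\EE\,\cE_0(H_n+\text{energy of the marks}),
\]
where $\Sigma^n$ carries the uniform measure and is revealed at level $r$. Adding a factor changes $\cE_0$ by at most $\beta$, and adding a mark changes it by at most $1$.

Given a marked system, define on its tilted space
\[
W^{\rm s}=\log\sum_s\exp\Big(h(s)+\sum_{a\le D}\theta_a(s,\sigma_{i(a,2)},\dots,\sigma_{i(a,K)})\Big),
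\qquad
W^{\rm e}=\theta(\sigma_{i_1},\dots,\sigma_{i_K}),
\]
with independent uniform sites. Since $m_r=1$, \eqref{eq:cocycle} shows that adding a new vertex together with its factors changes the value by $\EE\,\cE_0W^{\rm s}$. Likewise, adding a factor changes it by $\EE\,\cE_0W^{\rm e}$. If several of these are added at once, $\cE_0$ is applied to the sum of the corresponding terms.

\smallskip\noindent
\emph{Step 1: The Poisson ensemble.} The sites are the vertices. Let $\Phi_n$ be the value at size $n$, where $\sqrt N\le n\le N$. Consider the marked system on $n$ vertices whose number of factors is Poisson with mean
\[
\alpha(n+1)\Big(\frac n{n+1}\Big)^K=\alpha n-\alpha(K-1)+O(1/n).
\]
The system of size $n$ is obtained from it by adding a Poisson number of factors with mean $\alpha(K-1)+O(1/n)$. The system of size $n+1$ is obtained by adding one vertex. The number of factors containing this vertex exactly once is Poisson with mean $\alpha K+O(1/n)$. The mean number containing it more often is $O(1/n)$, and the mean number of marks that must be moved to it is $O(\nu/n)$. Hence
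\[
\Phi_{n+1}-\Phi_n=\EE\,\cE_0W^{\rm s}-\EE\,\cE_0\sum_{a\le D'}W^{\rm e}_a+O(\beta N^{-1/4}),
\]
where $D'$ is Poisson with mean $\alpha(K-1)$.

Apply Theorem~\ref{thm:decouple} to both terms, conditionally on $D$, $D'$, $h$ and the $\theta_a$. We may take $b=\beta D$ and $p\le KD$ in the first term, and likewise with $D'$ in the second. Note that $\EE[De^{\beta D}]\le\exp(Ce^\beta)$, and the same holds for $D'$. After decoupling, the sum over $a\le D'$ splits by additivity. We obtain
\begin{equation}\label{eq:increment}
\Phi_{n+1}-\Phi_n\ge\EE\,\cP(\bX)-\mathsf e\ge\cP_*-\mathsf e,\qquad \mathsf e=\exp(Ce^\beta)N^{-ce^{-\beta}}.
\end{equation}
Sum over $n$. Since $\Phi_{\lceil\sqrt N\rceil}=O(\beta\sqrt N)$ and $|\Phi_N-NF_N|\le\nu$, the lower bound follows.

\smallskip\noindent
\emph{Step 2: The regular ensemble.} Let $G(n,m)$ be the system with $n$ vertices and $m$ factors, attached by a uniform injection. The sites are now the free half-edges, each carrying the spin of its vertex. Marks are placed on these sites and do not use them up.

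Choose an integer $f\in[\sqrt N,\sqrt N+K)$ with $f\equiv dN\pmod K$. For $N^{3/4}\le n\le N$ with $n\equiv N\pmod K$, put $m=(dn-f)/K$ and let $\Phi_n$ be the value of $G(n,m)$. We compare $\Phi_n$ and $\Phi_{n+K}$ with the marked system $G_0=G(n,m-d(K-1))$.

The system $G(n,m)$ is $G_0$ with $d(K-1)=K\alpha(K-1)$ further factors. In $G(n+K,m+d)$, with probability $1-O(f/n)$, the $Kd$ half-edges of the last $K$ vertices belong to $Kd$ different factors. Conditionally on this event, the system is $G_0$ with $K$ further vertices and their factors.

The conditioning changes the value by $O(\beta f/n)$. To see this, extend the injection to a uniform bijection by adding $f$ dummy arguments, which carry the marks. If the event fails, resample the partners of these $Kd$ half-edges subject to the event, and repair the bijection by at most $Kd$ transpositions. The result has the conditional law. It differs from the original in $O(1)$ factors and, on average, in $O(1)$ marks.

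In both comparisons the new factors take $O(1)$ distinct free half-edges of $G_0$, and the marks must avoid these. Sampling the half-edges with replacement, and allowing marks on all sites of $G_0$, costs $O((\beta+\nu)/f)$. Therefore
\[
\Phi_{n+K}-\Phi_n=\EE\,\cE_0\sum_{a\le K}W^{\rm s}_a-\EE\,\cE_0\sum_{a\le d(K-1)}W^{\rm e}_a+O(\beta N^{-1/4}).
\]
As in \eqref{eq:increment}, Theorem~\ref{thm:decouple} bounds this below by $K(\cP_*-\mathsf e)$. Sum over $n$. The initial value is $O(\beta N^{3/4})$ and $\Phi_N=NF_N+O(\beta\sqrt N)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ground}]
Let $F_n(\beta)$ and $\cP_*(\beta)$ refer to the model $(\beta\theta,\beta h)$. Then $|F_n(\beta)/\beta-e_n|\le(\log q)/\beta$. For large $N$ take $\beta=\frac13\log\log N$. By Theorem~\ref{thm:main}, for all $n\ge N$,
\[
|e_n-\cP_*(\beta)/\beta|\le\frac{\log q}\beta+\exp\big(C(\log N)^{1/3}-c(\log N)^{2/3}\big)\le\frac C{\log\log N}.
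\]
Hence $(e_n)$ is a Cauchy sequence with the stated rate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compute}]
By Theorem~\ref{thm:main}, it suffices to approximate $F_N$ for some $N=\eps^{-O(1)}$. In the Poisson ensemble, discarding the instances with more than $CN$ factors causes an exponentially small error. The remaining instances and their spin configurations can be enumerated in time $\exp(O(N\log N))$.
\end{proof}

\appendix
\section{The interpolation bound}\label{app:upper}

The argument below is that of \cite{FL03,PT04}; see \cite{COP19} for regular graphs. We include it to obtain an explicit error in our setting.

\begin{proposition}\label{prop:upper}
In a convex model, $F_N\le\cP_*$ in the Poisson ensemble and $F_N\le\cP_*+C\beta N^{-1/3}$ in the regular ensemble.
\end{proposition}

\begin{proof}
Fix a filtered spin $\bX$. We begin with the Poisson ensemble and put $u=\alpha N$. For $t\in[0,1]$, consider the Hamiltonian made of the fields $h_i$ and of independent Poisson numbers of terms of the forms
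\[
\theta(\sigma_{i_1},\dots,\sigma_{i_K}),\qquad\theta(\sigma_i,X_2,\dots,X_K),\qquad\theta(X_1,\dots,X_K),
\]
with means $tu$, $(1-t)Ku$ and $t(K-1)u$ respectively. Every $X$ is a fresh copy of $\bX$. Let $\varphi(t)$ be the value of this system, defined as in Section~\ref{sec:free} but without marks. By additivity,
\begin{equation}\label{eq:ends}
\varphi(1)-\varphi(0)=NF_N-N\cP(\bX).
\end{equation}

The derivative of $\varphi$ with respect to one of the Poisson means is the mean increment caused by one further term. We compute it by \eqref{eq:cocycle}, Lemma~\ref{lem:expansion} and \eqref{eq:product}. For a tree $T$ with $\ell$ leaves, sample $\sigma^1,\dots,\sigma^\ell$ from the replica law of the tilted system. Let $R$ be the empirical measure of $(\sigma^1_i,\dots,\sigma^\ell_i)$ over the sites $i$, and let $\mu=EM^T_0$ be formed from $\bX$. Then
\[
\varphi'(t)=-u\sum_Tw(T)\,\EE\big[\Gamma_\ell(R,\dots,R)-K\Gamma_\ell(R,\mu,\dots,\mu)+(K-1)\Gamma_\ell(\mu,\dots,\mu)\big].
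\]
The series converges absolutely by \eqref{eq:mass}. Since $\Gamma_\ell$ is symmetric and multilinear, the bracket is the difference between a convex function and its tangent at $\mu$. Thus $\varphi'\le0$, and $F_N\le\cP(\bX)$.

In the regular ensemble take $u=\alpha N-N^{2/3}$, and attach the arguments $\sigma_i$ to half-edges by a uniform injection. If there are not enough half-edges, replace the Hamiltonian by $0$. Outside an event of probability $O(N^{-10})$, at least $N^{2/3}$ half-edges remain free, and the exceptional event contributes $O(\beta)$ to $\varphi$ and $\varphi'$. Let $R$ be the empirical measure over the free half-edges. Sampling them with replacement changes each mean increment by $O(\beta N^{-2/3})$, so $\varphi'\le C\beta N^{1/3}$. At $t=0$ and $t=1$, an expected number $O(N^{2/3})$ of terms must be added to fill the free half-edges. Hence \eqref{eq:ends} holds up to $O(\beta N^{2/3})$. None of these errors depends on $\bX$, and the claim follows by taking the infimum.
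\end{proof}

\begin{thebibliography}{99}

\bibitem{APS11} Y.~Abbasi-Yadkori, D.~P\'al, and C.~Szepesv\'ari. Improved algorithms for linear stochastic bandits. In \emph{Advances in Neural Information Processing Systems} 24, 2011.

\bibitem{AC98} M.~Aizenman and P.~Contucci. On the stability of the quenched state in mean-field spin-glass models. \emph{J. Stat. Phys.}, 92:765--783, 1998.

\bibitem{ASS03} M.~Aizenman, R.~Sims, and S.~Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B}, 68:214403, 2003.

\bibitem{BBPSZ25} D.~Bartl, M.~Beiglb\"ock, G.~Pammer, S.~Schrott, and X.~Zhang. The Wasserstein space of stochastic processes in continuous time. arXiv preprint, January 2025.

\bibitem{BGT13} M.~Bayati, D.~Gamarnik, and P.~Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. \emph{Ann. Probab.}, 41:4080--4115, 2013.

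\bibitem{BLO23} P.~Bonnier, C.~Liu, and H.~Oberhauser. Adapted topologies and higher rank signatures. \emph{Ann. Appl. Probab.}, 33, 2023.

\bibitem{COP19} A.~Coja-Oghlan and W.~Perkins. Spin systems on Bethe lattices. \emph{Comm. Math. Phys.}, 372:441--523, 2019.

\bibitem{FL03} S.~Franz and M.~Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.}, 111:535--564, 2003.

\bibitem{GT04} F.~Guerra and F.~L. Toninelli. The high temperature region of the Viana--Bray diluted spin glass model. \emph{J. Stat. Phys.}, 115:531--555, 2004.

\bibitem{Ho26} F.-H. Ho. Convergence of the free energy of vector spin glasses with non-convex interactions. arXiv:2609.39307, 2026.

\bibitem{HK84} D.~N. Hoover and H.~J. Keisler. Adapted probability distributions. \emph{Trans. Amer. Math. Soc.}, 286:159--201, 1984.

\bibitem{MP01} M.~M\'ezard and G.~Parisi. The Bethe lattice spin glass revisited. \emph{Eur. Phys. J. B}, 20:217--233, 2001.

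\bibitem{OAI26} OpenAI. The M\'ezard--Parisi formula for diluted spin glasses. Preprint, September 23, 2026. \texttt{github.com/openai/math}.

\bibitem{OAI26b} OpenAI. Computing the random 3-SAT threshold. Preprint, September 27, 2026.

\bibitem{Pa26a} D.~Panchenko. The M\'ezard--Parisi formula. arXiv:2610.39545, 2026.

\bibitem{Pa26b} D.~Panchenko. The M\'ezard--Parisi formula for diluted Potts models. arXiv:2611.20345, 2026.

\bibitem{Pa26c} D.~Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973, 2026.

\bibitem{PT04} D.~Panchenko and M.~Talagrand. Bounds for diluted mean-fields spin glass models. \emph{Probab. Theory Related Fields}, 130:319--336, 2004.

\bibitem{Sm63} S.~A. Smolyak. Quadrature and interpolation formulas for tensor products of certain classes of functions. \emph{Soviet Math. Dokl.}, 4:240--243, 1963.

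\end{thebibliography}
\end{document}
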